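\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jX}{\langle X\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[NLS with a prescribed blow-up set]{Blow-up solutions for $L^2$-supercritical NLS equations with a prescribed blow-up set}
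\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sets on which a solution of the focusing equation $i\partial_tu+\Delta u+|u|^{p-1}u=0$ can blow up. The known examples are finite sets, and spheres obtained by a symmetry reduction. We prove that if the equation has a finite energy self-similar profile in dimension $d$, then every nonempty compact subset of every smooth submanifold of codimension $d$ is the blow-up set of a smooth solution with finite mass and energy. This holds on $\R^N$ and on every closed Riemannian manifold. It applies to the cubic equation with $d=3$, and to every $d$ when $p$ is slightly larger than $1+4/d$. In particular, ellipses, segments, knots and Cantor sets are blow-up sets.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $(M,g)$ be either the Euclidean space $\R^N$ or a smooth closed Riemannian manifold of dimension $N$. The subject of this paper is the focusing nonlinear Schr\"odinger equation
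\begin{equation}\label{NLS}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad p>1.
\end{equation}
Its smooth decaying solutions conserve the mass and the energy,
$$\int|u|^2\qquad\text{and}\qquad\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}.$$
We set
$$\alpha=\frac2{p-1},\qquad s_d=\frac d2-\alpha\quad(d\ge1).$$
On $\R^N$ the equation is invariant under $u\mapsto\lambda^\alpha u(\lambda^2t,\lambda X)$, and the critical Sobolev index is $s_N$. The problem is $L^2$ critical if $s_N=0$ and $L^2$ supercritical if $s_N>0$. In both cases the virial identity produces solutions on $\R^N$ that blow up in finite time \cite{SS}, but it does not say where they blow up.

\subsection{On self-similar blow-up}
Self-similar solutions are built from the following objects.

\begin{definition}
Assume $0<s_d<1$. A \emph{finite energy profile} for $(d,p)$ is a nonzero radial function $Q\in C^2(\R^d)$ with $\nabla Q\in L^2$ and $Q\in L^{p+1}$, such that
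\begin{equation}\label{prof}
\Delta Q+\frac i2(\gamma Q+y\cdot\nabla Q)+f(Q)=0
\end{equation}
for some $\gamma\in\C$ with $\Re\gamma=\alpha$.
\end{definition}

The \emph{bubble} associated with $Q$ is
\begin{equation}\label{U}
U(\tau,x)=\tau^{-\gamma/2}Q\big(x/\sqrt\tau\big),\qquad\tau>0,\ x\in\R^d.
\end{equation}
For every constant $T$, the function $U(T-t,x)$ solves \eqref{NLS} on $\R^d$. The profile equation is often written $\Delta\Psi-\Psi+ib(\alpha\Psi+y\cdot\nabla\Psi)+f(\Psi)=0$ with $b>0$. A rescaling turns this into \eqref{prof} with $\gamma=\alpha+i/b$. We will use two existence results.

\begin{theorem}[Existence of profiles]\label{known}
A finite energy profile exists in the following cases.
\begin{enumerate}
\item {\rm(Bahri, Martel, Rapha\"el \cite{BMR})} $d\ge1$ and $1+\frac4d<p<1+\frac4d+\epsilon_d$, for some $\epsilon_d>0$.
\item {\rm(Donninger, Sch\"orkhuber \cite{DS}; see also Dahne, Figueras \cite{DF})} $d=3$ and $p=3$.
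\end{enumerate}
\end{theorem}

The proofs of (2) are computer assisted. Self-similar blow-up at one point for $H^1$ data was obtained by Merle, Rapha\"el and Szeftel \cite{MRS1} in the slightly supercritical case. Its finite codimensional stability was studied by Z.~Li \cite{ZLi}.

\subsection{Solutions with a prescribed blow-up set}
We normalize the blow-up time to be $0$.

\begin{definition}
Let $u$ be a smooth solution of \eqref{NLS} on $[t_0,0)\times M$. Its \emph{blow-up set} consists of the points $X\in M$ such that $u$ is unbounded on $[t_0,0)\times V$ for every neighborhood $V$ of $X$.
\end{definition}

Finite sets have been prescribed for many equations:
\begin{itemize}
\item Merle \cite{M90}, Planchon, Rapha\"el \cite{PR} and Fan \cite{Fan} treat the $L^2$ critical NLS;
\item X.~Li \cite{XLi} treats type II blow-up for the energy supercritical NLS;
\item Merle \cite{M92} treats the heat equation, and Lan \cite{Lan} the slightly supercritical generalized KdV equation.
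\end{itemize}
For the $L^2$ critical NLS, the recent preprint \cite{Mass} shows that the mass of an $H^1$ solution concentrates at only finitely many points. In the supercritical case infinite blow-up sets do occur:
\begin{itemize}
\item Rapha\"el \cite{R} and Rapha\"el, Szeftel \cite{RS} obtain a sphere, for radial solutions with $p=5$;
\item Holmer, Roudenko \cite{HR} and Zwiers \cite{Zw} obtain a sphere of codimension two, for cylindrically symmetric solutions with $p=3$;
\item Godet \cite{God} obtains a circle on a rotationally symmetric surface, with $p=5$.
\end{itemize}
Radial rings with $p>5$ were observed numerically in \cite{BFG}. In each of these works the blow-up set is an orbit of a symmetry group, and the problem reduces to blow-up at one point of the quotient.

This leaves open whether \eqref{NLS} can blow up on a curve without symmetry such as an ellipse, on a curve with endpoints, or on an infinite totally disconnected set. For the heat equation the question about the ellipse is a classical one, see \cite{Zaag}. Arbitrary compact sets are known to be blow-up sets for nonlinear wave equations \cite{KL,KV,CMZ}, and for Schr\"odinger equations with a nonconservative source \cite{CHM}. Those constructions start from a blow-up solution of the ODE obtained by deleting the Laplacian. For \eqref{NLS} this ODE conserves $|u|$, so a different mechanism is needed.

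\subsection{Statement of the main theorem}
Let $\Sigma\subset M$ be a smooth embedded submanifold of codimension $d$, not necessarily compact or connected. We write the points of a tubular neighborhood $\cV$ of $\Sigma$ as $X=\exp_z(x)$, where $z\in\Sigma$ and $x$ is a normal vector at $z$. Since $Q$ is radial, $U(\tau,x)$ is defined for such $x$.

\begin{theorem}[Main Theorem]\label{MT}
Let $1\le d\le N$, and let $Q$ be a finite energy profile for $(d,p)$. Let $\Sigma\subset M$ be a smooth embedded submanifold of codimension $d$, and let $K\subset\Sigma$ be a nonempty compact set. Then there exist $t_0<0$ and a smooth solution $u\in C([t_0,0),H^\infty(M))$ of \eqref{NLS} whose blow-up set is exactly $K$. It has the following properties.
\begin{enumerate}
\item There is a smooth function $T\ge0$ on $\Sigma$, with zero set $K$, such that near $\{0\}\times K$
\begin{equation}\label{asy}
u(t,\exp_z(x))=U\big(T(z)-t,x\big)\big(1+O(\rho^{1/2})\big),\qquad\rho^2=T(z)-t+|x|^2.
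\end{equation}
\item The rate is self-similar: $\|u(t)\|_{L^\infty}\lesssim|t|^{-\frac1{p-1}}$, and $|t|^{\frac1{p-1}}|u(t,z)|\to|Q(0)|>0$ as $t\to0$, uniformly for $z\in K$.
\item As $t\to0$, $u(t)$ converges to a function $u^*$ in $L^2(M)$ and in $C^\infty_{\rm loc}(M\setminus K)$. There is a constant $c_*>0$, depending only on $Q$ and $N$, such that
\begin{equation}\label{dens}
\lim_{R\to0}\frac1{R^{2s_N}}\int_{B(X,R)}|u^*|^2=
\begin{cases}c_*&\text{if }X\in K,\\0&\text{if }X\notin K.\end{cases}
\end{equation}
\end{enumerate}
\end{theorem}

Together with Theorem \ref{known}, this gives unconditional statements.

\begin{corollary}\label{cor}
Each of the following sets is the blow-up set of a smooth solution of \eqref{NLS} with finite mass and energy.
\begin{enumerate}
\item For $p=3$ and $N\ge3$, any nonempty compact subset of a submanifold of codimension three. This includes $K\times\{0\}\subset\R^{n+3}$ for every nonempty compact $K\subset\R^n$.
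\item For $5<p<5+\epsilon_1$, any nonempty compact subset of a hypersurface. In $\R^2$ this includes ellipses, segments and the Cantor subsets of a line.
\item For $3<p<3+\epsilon_2$, any smooth knot or link in $\R^3$.
\end{enumerate}
\end{corollary}

\noindent{\it Comments on Theorem \ref{MT}:}

{\it 1. The size of the blow-up set.} By Vitali's covering lemma, the set where a finite measure has positive upper $2s_N$-density has Hausdorff dimension at most $2s_N=N-d+2s_d$. When $s_d<1/2$, as in the slightly supercritical case, the dimension of $\Sigma$ is therefore the largest integer compatible with \eqref{dens}.

{\it 2. Curved geometry.} On a general closed manifold the virial argument is not available. The earlier constructions known to us concern the $L^2$ critical power \cite{BGT,Bou}, or assume flatness or symmetry. Corollary \ref{cor} shows that the cubic equation has blow-up solutions on every closed Riemannian manifold of dimension at least three. No condition such as minimality is imposed on $\Sigma$.

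{\it 3. Other profiles.} The sign of the nonlinearity and the condition $s_d<1$ play no role after Proposition \ref{smooth}. The theorem thus holds, with either sign, for any radial bubble with $s_d>0$ that satisfies the conclusion of that proposition. Defocusing profiles were recently constructed in \cite{BCGS}; we do not verify this condition for them.

{\it 4. What is not proved.} We make no claim of stability. The endpoint $s_d=0$, which is the log-log regime of \cite{R,RS,HR,Zw}, is not covered. In particular we do not treat curves for the cubic equation in $\R^3$.

\subsection{Outline of the proof}
Our ansatz resembles that of Lan \cite{Lan}. He regards a solution as a decoupled sum of self-similar bubbles, each with its own blow-up time $T_j$. He then adjusts the parameters so that these times coincide and the bubbles end at the desired points. Here the index $j$ corresponds to a point $z\in\Sigma$. Each normal fiber carries one bubble, with blow-up time $T(z)$. The bubbles over $K$ are synchronized and all the others are delayed. If $T$ is very flat near $K$, neighboring bubbles interact weakly at their own scale.

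There are now infinitely many parameters, so we do not use the Brouwer argument of \cite{Lan}. We make the adjustment order by order, and then integrate backward in time.

\subsubsection{The linearized equation (Section 2)}
We show that $U$ is smooth and has no zero up to the blow-up time, away from the singular point. We then solve the linearized equation for a source of any homogeneity. We need no information on the unstable modes of $Q$: they produce only powers of $\log\rho$.

\subsubsection{The approximate solution (Section 3)}
We remove the errors due to the geometry and to the interaction of the bubbles, to all orders in $\rho$. A Taylor expansion in time then makes the error $O(|t|^\infty)$ on all of $M$.

Flat blow-up times appear in \cite{KV,CMZ,CHM} for ODE blow-up. Bubbles modulated in a transverse variable were used for the heat equation in \cite{CMR,MRS3}. Expansions along a submanifold are familiar from elliptic concentration problems \cite{MM}. As in \cite{CN}, we deal with the limited smoothness of $f$ by using solutions that do not vanish.

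\subsubsection{The exact solution (Sections 4 and 5)}
Because the rate is self-similar, the linearized flow grows at most like a power of $1/|t|$. An error $O(|t|^\infty)$ can therefore be removed by solving backward from $t=0$, in the manner of \cite{M90,BW,MRS2}.

\subsection{Notations}
We write $a\lesssim b$ if $a\le Cb$. The constant may depend on the data of Theorem \ref{MT} and on the indices in the estimate, but not on $t$ or $X$. We put $\jX=(1+|X|^2)^{1/2}$ if $M=\R^N$, and $\jX=1$ if $M$ is closed. We fix $\chi\in C_c^\infty((-1,1))$ equal to $1$ near $0$. The real linear differential of $f$ is denoted by $f'$. Finally, we set
$$\HH=\big([0,\infty)\times\R^d\big)\setminus\{(0,0)\},\qquad\rho=(\tau+|x|^2)^{1/2}.$$
A function $h$ on $\HH$ is \emph{homogeneous of degree $\kappa$} if $h(\lambda^2\tau,\lambda x)=\lambda^\kappa h(\tau,x)$ for all $\lambda>0$.

\section{Self-similar bubble and linearized equation}

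\subsection{Regularity of the bubble}
The leading asymptotics of profiles are well known, see \cite{SS,BMR}. We need them to all orders, so we include a proof.

\begin{proposition}\label{smooth}
The function $U$ extends to a smooth function on $\HH$ with no zero.
\end{proposition}

\begin{proof}
{\bf Step 1.} \emph{$Q$ has no zero.} Uniqueness for the radial initial value problem gives $Q(0)\ne0$. Multiply \eqref{prof} by $\bar Q$, take the imaginary part and integrate. With $r=|y|$ we get
$$r^{d-1}\Big(\Im(\bar QQ')+\frac r4|Q|^2\Big)=\frac{s_d}2\int_0^r|Q(\varrho)|^2\varrho^{d-1}\,d\varrho>0.$$
Hence $Q$ has no zero, and it is smooth by elliptic regularity.

{\bf Step 2.} \emph{As $r\to\infty$, we have $r^\gamma Q\to c_0\ne0$ and $Q'=O(r^{-\alpha-1})$.}
By the Cauchy--Schwarz inequality, the derivative of $|Q|^{(p+3)/2}$ is integrable on $[1,\infty)$. Since $Q\in L^{p+1}$, it follows that $Q\to0$. So $\delta(r)=r^{-2}+|Q|^{p-1}$ tends to $0$.

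Put $D=r\partial_r$ and $V=\gamma(\gamma+2-d)r^{-2}+|Q|^{p-1}$. Equation \eqref{prof} reads
$$\Big(D+d-2-\gamma+\frac{ir^2}2\Big)(D+\gamma)Q+r^2VQ=0.$$
Let $Y_2=(D+\gamma)Q-2iVQ$ and $Y_1=Q-2ir^{-2}Y_2$. We have $|VQ|+|D(VQ)|\lesssim\delta(|Q|+|DQ|)$. Hence, for large $r$,
\begin{equation}\label{sys}
\begin{aligned}
DY_1&=-\gamma Y_1+O\big(\delta(|Y_1|+|Y_2|)\big),\\
DY_2&=\Big(\gamma+2-d-\frac{ir^2}2\Big)Y_2+O\big(\delta(|Y_1|+|Y_2|)\big).
\end{aligned}
\end{equation}
The pair $(Y_1,Y_2)$ never vanishes, because $Q$ does not.

Let $\Lambda=2|\gamma|+2$. At a large $r$ where $|Y_2|=\Lambda|Y_1|$, we have $D\log|Y_2/Y_1|=2(1-s_d)+o(1)>0$. So if $|Y_2|\ge\Lambda|Y_1|$ holds at one large $r$, it holds for all larger $r$. In that case $|DQ|\gtrsim|Y_2|=r^{\alpha+2-d+o(1)}$. Then $|Q'|^2r^{d-1}\ge r^{1-2s_d+o(1)}$, which contradicts $\nabla Q\in L^2$.

Therefore $|Y_2|<\Lambda|Y_1|$ for large $r$. This gives $Q=Y_1(1+O(r^{-2}))$, $|DQ|\lesssim|Q|$ and $DY_1=(-\gamma+O(\delta))Y_1$. We first deduce $|Q|=r^{-\alpha+o(1)}$, so that $\delta=O(r^{-1})$. Integrating once more shows that $r^\gamma Y_1$ has a nonzero limit.

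{\bf Step 3.} Write $r^\gamma Q(r)=q(\sigma)$ with $\sigma=r^{-2}$, so that $U=|x|^{-\gamma}q(\tau/|x|^2)$. By Step 2, $q\to c_0$ and $q'=O(1/\sigma)$ as $\sigma\to0$. It remains to show that each $q_k=\partial_\sigma^kq$ is bounded on $(0,1]$.

Let $P_a=4\sigma^2\partial_\sigma+4a\sigma-i$. Equation \eqref{prof} and its derivatives take the form
$$P_{a_k}q_k=G_k,\qquad a_k=\gamma+2k-\frac d2\qquad(k\ge1).$$
Here $G_1=-\gamma(\gamma+2-d)q-f(q)$ and $G_{k+1}=G_k'-4a_kq_k$. Thus $G_k$ is a smooth function of $(q,q_1,\dots,q_{k-1})$ for $q\ne0$. Note that $\Re a_k=2k-s_d>1$.

We have $(\sigma^ae^{i/(4\sigma)}h)'=\frac14\sigma^{a-2}e^{i/(4\sigma)}P_ah$. Integrating from $0$ gives, for $\Re a>1$ and $j\ge1$,
\begin{equation}\label{fact}
h=O(1/\sigma)\ \text{ and }\ P_ah=O(\sigma^j)\quad\Longrightarrow\quad h=O(\sigma^{j-1}).
\end{equation}

Assume that $q,\dots,q_{k-1}$ are bounded and that $q_k=O(1/\sigma)$. Then $G_k=O(1)$ and $G_k'=O(1/\sigma)$, so
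$$P_{a_k}(q_k-iG_k)=-4i(\sigma^2G_k'+a_k\sigma G_k)=O(\sigma).$$
By \eqref{fact}, $q_k$ is bounded, and hence so is $G_k'$. It follows that
$$P_{a_k}(q_k-iG_k-4a_k\sigma G_k)=O(\sigma^2).$$
Using \eqref{fact} again, we get $q_k-iG_k=O(\sigma)$. Then $4\sigma^2q_{k+1}=i(q_k-iG_k)-4a_k\sigma q_k=O(\sigma)$, which closes the induction.
\end{proof}

The set $\HH$ is star-shaped about $(1,0)$. Hence $U=e^{\Phi_0}$ with $\Phi_0$ smooth on $\HH$. The function $\Phi_0+\gamma\log\rho$ is radial in $x$ and homogeneous of degree $0$.

\subsection{Solvability of the linearized equation}
We introduce the real linear operators
\begin{gather*}
Lh=-i\partial_\tau h+\Delta_xh+f'(U)h,\\
\cL\psi=U^{-1}L(U\psi)=-i\partial_\tau\psi+\Delta_x\psi+2\nabla_x\Phi_0\cdot\nabla_x\psi+(p-1)|U|^{p-1}\Re\psi.
\end{gather*}
Let $\mathcal H$ be the space of smooth functions $\phi:\HH\to\C$ that are homogeneous of degree $0$ and whose orbit under $O(d)$ spans a finite dimensional space. For $m\in\R$, let $\cP_m$ be the space of finite sums of functions
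$$\rho^m(\log\rho)^j\phi,\qquad j\ge0,\quad\phi\in\mathcal H.$$
We have $\cP_m\cP_{m'}\subset\cP_{m+m'}$, $\partial_x\cP_m\subset\cP_{m-1}$ and $\partial_\tau\cP_m\subset\cP_{m-2}$. Also $x_l\in\cP_1$, $\Phi_0\in\cP_0$ and $|U|^{p-1}\in\cP_{-2}$.

\begin{proposition}\label{onto}
For every $m_0\in\R$, the map $\cL:\cP_{m_0}\to\cP_{m_0-2}$ is onto.
\end{proposition}

\begin{proof}
Each element of $\mathcal H$ is a finite sum of elements of the form $\phi=Y(x)\tilde\phi(\tau,x)$. Here $Y$ is a real harmonic polynomial, homogeneous of some degree $\ell$, and $\tilde\phi$ is smooth on $\HH$ and radial in $x$. Fix such a $\phi$. For $m,c\in\R$ consider the equation
\begin{equation}\label{lin}
Lh=c\,U\rho^{m-2}\phi,
\end{equation}
where $h$ is homogeneous of degree $m-\gamma$ and is the product of $Y$ and a radial function. This is a second order ODE for a complex valued function. We solve it from both ends.

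{\bf Step 1.} \emph{Solutions smooth for $\tau>0$.} Write $h(1,y)=Y(y)W(|y|)$. Then \eqref{lin} becomes
$$W''+\frac{d+2\ell-1}rW'+\frac i2\big((\gamma-m+\ell)W+rW'\big)+f'(Q)W=c\,(1+r^2)^{\frac{m-2}2}Q\,\tilde\phi(1,\cdot).$$
This is a radial elliptic equation in dimension $d+2\ell$ with smooth coefficients. By Volterra iteration, for each $\xi\in\C$ it has a unique smooth radial solution with $W(0)=\xi$. The solution is real linear in $(\xi,c)$, real analytic in $m$, and jointly smooth in $(m,y)$.

{\bf Step 2.} \emph{Solutions smooth for $x\ne0$.} Write $h=|x|^{m-\gamma-\ell}Y(x)w(\sigma)$ with $\sigma=\tau/|x|^2$. Then \eqref{lin} becomes
\begin{equation}\label{out}
4\sigma^2w''-iw'+A_m\sigma w'+\big(B_m+f'(q)\big)w=c\,(1+\sigma)^{\frac{m-2}2}F(\sigma).
\end{equation}
Here $A_m$ and $B_m$ are complex polynomials in $m$, and $F$ is smooth on $[0,\infty)$. We claim that for each $\zeta\in\C$ there is a unique solution that is smooth on $[0,\infty)$ and satisfies $w(0)=\zeta$.

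The term $-iw'$ determines all Taylor coefficients of $w$ at $0$ recursively. They are polynomials in $m$. Let $w_n$ be the resulting Taylor polynomial of degree $n$. Let $e_n=O(\sigma^n)$ be the right side of \eqref{out} minus the left side evaluated at $w_n$. We look for $w=w_n+\int_0^\sigma b$, with $b$ continuous on $[0,1]$ and $\sup_{(0,1]}\sigma^{1-n}|b|<\infty$. Then \eqref{out} is equivalent to
$$b(\sigma)=\int_0^\sigma e^{\frac i{4s}-\frac i{4\sigma}}\Big[e_n(s)-A_ms\,b(s)-\big(B_m+f'(q(s))\big)\int_0^sb\Big]\frac{ds}{4s^2}.$$
In the weighted norm above, the linear operator on the right has norm at most $C/(n-1)$, uniformly for $m$ in a bounded set. For large $n$ there is thus a unique solution. The Neumann series shows that it is real analytic in $m$. By uniqueness, $w$ does not depend on $n$.

It follows that $w-w_n$, its first $\sigma$-derivative, and all their $m$-derivatives are $O(\sigma^{n-1})$, for every large $n$. By \eqref{out}, each further $\sigma$-derivative costs at most a factor $\sigma^{-2}$. As $n$ is arbitrary, $w$ is jointly smooth in $(m,\sigma)$ up to $\sigma=0$. It extends to $\sigma>1$ because the equation is linear. This proves the claim.

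{\bf Step 3.} \emph{Matching.} The solutions of Steps 1 and 2 define one smooth function on $\HH$ exactly when their values and first derivatives agree at $r=\sigma=1$. This condition is a system of four real linear equations,
$$\mathsf M(m)(\xi,\zeta)=c\,\mathsf b(m),\qquad(\xi,\zeta)\in\C^2=\R^4,$$
with $\mathsf M$ and $\mathsf b$ real analytic on $\R$. We show that $\mathsf D(m)=\det\mathsf M(m)$ is not identically zero.

Suppose that $\mathsf D(m)=0$ and $m<-s_d$. Then $Lh=0$ has a nonzero solution that is smooth on $\HH$ and homogeneous of degree $m-\gamma$. It satisfies $|\partial_\tau^j\partial_x^\beta h|\lesssim\rho^{m-\alpha-2j-|\beta|}$. Hence $h\in C^1((0,\infty),H^2(\R^d))$, and by homogeneity
$$\|h(\tau)\|_{L^2}^2=\tau^{m+s_d}\|h(1)\|_{L^2}^2>0.$$
On the other hand, the equation gives
$$\Big|\frac d{d\tau}\|h(\tau)\|_{L^2}^2\Big|\le\frac{2p\|Q\|_{L^\infty}^{p-1}}\tau\|h(\tau)\|_{L^2}^2.$$
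So $|m+s_d|\le2p\|Q\|_{L^\infty}^{p-1}$. Therefore $\mathsf D(m)\ne0$ for all sufficiently negative $m$.

{\bf Step 4.} Take $c=\mathsf D(m)$ and $(\xi,\zeta)=\operatorname{adj}(\mathsf M(m))\,\mathsf b(m)$, and write the resulting solution as $h=U\rho^m\psi_m$. The function $\psi_m$ is jointly smooth on $\R\times\HH$. It lies in $\mathcal H$ together with its $m$-derivatives, and
$$\cL(\rho^m\psi_m)=\mathsf D(m)\rho^{m-2}\phi.$$
By analyticity, $\mathsf D(m)=(m-m_0)^\nu\mathsf D_1(m)$ with $\nu$ finite and $\mathsf D_1(m_0)\ne0$. Divide by $\mathsf D_1$ and differentiate $\nu+j$ times at $m_0$:
$$\cL\Big(\partial_m^{\nu+j}\frac{\rho^m\psi_m}{\mathsf D_1(m)}\Big|_{m=m_0}\Big)=\frac{(\nu+j)!}{j!}\,\rho^{m_0-2}(\log\rho)^j\phi.$$
The argument of $\cL$ belongs to $\cP_{m_0}$, which completes the proof.
\end{proof}

\section{Construction of the approximate solution}
We look for an approximate solution of the form $v=e^\Phi$. Then $i\partial_tv+\Delta v+f(v)=v\,\cN(\Phi)$, where
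$$\cN(\Phi)=i\partial_t\Phi+\Delta\Phi+g(\nabla\Phi,\nabla\Phi)+e^{(p-1)\Re\Phi}$$
and $g$ is extended complex bilinearly.

\subsection{Choice of the blow-up times}
Choose $\vartheta\in C^\infty(\Sigma,[0,1])$ with zero set $K$. Put $T=e^{-1/\vartheta}$ outside $K$, and $T=0$ on $K$. In local coordinates on $\Sigma$ we have, locally uniformly,
\begin{equation}\label{flat}
|\partial_z^\beta T|\lesssim\vartheta^{-2|\beta|}T\lesssim T^{3/4}\qquad\text{for every }\beta.
\end{equation}

From now on $\tau=T(z)-t$ and $-1\le t\le0$. Thus $\rho$ and $\Phi_0$ become functions of $(t,X)\in[-1,0]\times\cV$. The function $\rho^2$ is smooth and vanishes exactly on $\{0\}\times K$. We have $\rho^2\ge|t|$ and $\rho^2\ge T$.

For $\mu\in\R$, let $S^\mu$ be the space of smooth functions $F$ on $([-1,0]\times\cV)\setminus(\{0\}\times K)$ such that
$$|\partial_{t,X}^\beta F|\lesssim\rho^{\mu-2|\beta|}\qquad\text{for every }\beta,$$
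uniformly for $X$ in compact subsets of $\cV$. It is defined by countably many seminorms. The elements of $S^\infty=\bigcap_\mu S^\mu$ extend smoothly by zero to $\{0\}\times K$.

The spaces $S^\mu$ only serve to measure remainders. The decoupling of the bubbles is expressed by a finer grading.

\begin{definition}
Fix a chart of $\Sigma$ with an orthonormal frame of the normal bundle. A \emph{term of weight $\mu\in\frac12\mathbb Z$} is a function
$$a(z)\,\psi\big(T(z)-t,x\big)$$
with the following properties, for some integers $m$ and $n\ge0$ such that $\mu=m+\frac32n$:
\begin{itemize}
\item $\psi\in\cP_m$;
\item $a$ is real and smooth, and $|\partial_z^\beta a|\lesssim T^{3n/4}$ locally uniformly, for every $\beta$.
\end{itemize}
We let $\cT_\mu$ be the space of functions that are, locally over $\Sigma$, finite sums of terms of weight $\mu$. We write $F\in\cE_\mu$ if there exist $F_\nu\in\cT_\nu$, for $\nu=\mu,\mu+\frac12,\dots$, such that
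$$F-\sum_{\nu\le J}F_\nu\in S^J\qquad\text{for every integer }J\ge\mu.$$
\end{definition}

The space $\cT_\mu$ does not depend on the chart or on the frame, because $O(d)$-orbits in $\mathcal H$ span finite dimensional spaces. By a partition of unity, membership in $\cE_\mu$ can be checked locally over $\Sigma$. Since $T^{3/4}\le\rho^{3/2}$, we have $\cT_\mu\subset\cE_\mu\subset S^{\mu-1/4}$. The loss of $1/4$ absorbs the logarithms.

\begin{lemma}\label{calc}
The following rules hold.
\begin{enumerate}
\item $\cE_\mu\cE_\nu\subset\cE_{\mu+\nu}$, and $\cE_\mu$ is closed under complex conjugation. If $\psi\in\cE_\mu$ with $\mu\ge1$, then $e^\psi-1-\psi\in\cE_{2\mu}$.
\item A smooth function of $X$ lies in $\cE_0$. It lies in $\cE_1$ if it vanishes on $\Sigma$.
\item In the local coordinates $(t,z,x)$, we have $\partial_x\cE_\mu\subset\cE_{\mu-1}$ and $\partial_z\cE_\mu\subset\cE_{\mu-1/2}$.
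\item Let $\cL$ act with $z$ frozen and $\partial_\tau=-\partial_t$. Then $\cL:\cT_\mu\to\cT_{\mu-2}$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
Weights add under multiplication, and $S^\mu S^\nu\subset S^{\mu+\nu}$. The remainder of order $n$ in the Taylor expansion of $e^\psi$ is $\psi^n$ times an entire function of $\psi$, so it lies in $S^{3n/4}$. This proves (1). Taylor's formula in $x$ proves (2).

For (3), the rule for $\partial_x$ follows from $\partial_x\cP_m\subset\cP_{m-1}$. Next,
$$\partial_z\big[a\,\psi(T-t,x)\big]=(\partial_za)\,\psi+(a\,\partial_zT)\,\partial_\tau\psi.$$
The first term has weight $\mu$. By \eqref{flat}, the second has weight $\mu+\frac32-2$.

For (4), we have $\cL(a\psi)=a\cL\psi$ because $a$ is real and depends only on $z$. We apply Proposition \ref{onto} to each term and add the results with a partition of unity on $\Sigma$.
\end{proof}

\subsection{Expansion near the blow-up set}

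\begin{proposition}\label{inner}
There exists $\psi\in S^{1/2}$ such that $\cN(\Phi_0+\psi)\in S^\infty$.
\end{proposition}

\begin{proof}
Consider the operator acting in each fiber separately,
$$\cN_0(\Phi)=i\partial_t\Phi+\Delta_x\Phi+\nabla_x\Phi\cdot\nabla_x\Phi+e^{(p-1)\Re\Phi}.$$
We have $\cN_0(\Phi_0)=0$, and the linearization of $\cN_0$ at $\Phi_0$ is $\cL$.

Along $\Sigma$ the metric is block diagonal in the coordinates $(z,x)$, and its $x$-block is the identity. Hence $\Delta-\Delta_x$ is a sum of operators of two kinds:
\begin{itemize}
\item $\partial_x\partial_x$ and $\partial_x\partial_z$, with smooth coefficients that vanish on $\Sigma$;
\item $\partial_z\partial_z$, $\partial_x$ and $\partial_z$, with smooth coefficients.
\end{itemize}
By Lemma \ref{calc}, $\Delta-\Delta_x$ maps $\cE_\mu$ to $\cE_{\mu-1}$. In the same way, the bilinear map $g(\nabla\Phi,\nabla\Psi)-\nabla_x\Phi\cdot\nabla_x\Psi$ sends $\cE_\mu\times\cE_\nu$ to $\cE_{\mu+\nu-1}$.

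Since $\Phi_0\in\cT_0$, we obtain $\cN(\Phi_0)\in\cE_{-1}$. Using also $|U|^{p-1}\in\cT_{-2}$ and Lemma \ref{calc}(1), we obtain
\begin{equation}\label{step}
\cN(\Phi+\psi)-\cN(\Phi)-\cL\psi\in\cE_{\mu-1}\qquad\text{if }\Phi\in\Phi_0+\cE_1,\ \psi\in\cT_\mu,\ \mu\ge1.
\end{equation}

We now define $\psi_\mu\in\cT_\mu$ for $\mu=1,\frac32,2,\dots$ by induction. Put $\Phi_{<\mu}=\Phi_0+\sum_{1\le\nu<\mu}\psi_\nu$, and assume that $\cN(\Phi_{<\mu})\in\cE_{\mu-2}$. This is true for $\mu=1$. Write $\cN(\Phi_{<\mu})\in F+\cE_{\mu-3/2}$ with $F\in\cT_{\mu-2}$, and choose $\psi_\mu$ with $\cL\psi_\mu=-F$. By \eqref{step}, $\cN(\Phi_{<\mu}+\psi_\mu)\in\cE_{\mu-3/2}$. This is the assumption for $\mu+\frac12$.

Finally we sum the series by Borel's method. As $\delta\to0$, the function $\chi(\rho^2/\delta)$ stays bounded in $S^0$. Since $\psi_\mu\in S^{\mu-1/4}$, the product $\chi(\rho^2/\delta)\psi_\mu$ tends to $0$ in $S^{\mu-1/2}$. If $\delta_\mu\to0$ fast enough, then
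$$\psi=\sum_{\mu\ge1}\chi(\rho^2/\delta_\mu)\,\psi_\mu$$
belongs to $S^{1/2}$, and $\Phi_0+\psi-\Phi_{<\mu}\in S^{\mu-1/2}$ for every $\mu$. It follows that $\cN(\Phi_0+\psi)-\cN(\Phi_{<\mu})\in S^{\mu-5}$. Hence $\cN(\Phi_0+\psi)\in S^{\mu-5}$ for every $\mu$.
\end{proof}

\subsection{Correction away from the blow-up set}
Fix an integer $A\ge N$ with $A(p-1)\ge2$.

\begin{proposition}\label{app}
There is a smooth function $v=e^\Phi$ on $([-1,0]\times M)\setminus(\{0\}\times K)$ with the following properties.
\begin{enumerate}
\item Near $\{0\}\times K$ we have $v=U(T(z)-t,x)(1+O(\rho^{1/2}))$.
\item For $t<0$ and $l\ge1$,
\begin{equation}\label{vb}
\jX^{-A}\lesssim|v|\lesssim|t|^{-\alpha/2}\jX^{-A},\qquad|\nabla^l\Phi|\lesssim|t|^{-l}.
\end{equation}
\item For $t<0$ and all $l,n\ge0$, the error $E=i\partial_tv+\Delta v+f(v)$ satisfies
\begin{equation}\label{Eb}
|\nabla^lE|\lesssim|t|^n\jX^{-n}.
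\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\chi_K\in C_c^\infty(\cV,[0,1])$ equal to $1$ near $K$, and put
$$\Phi_1=\chi_K(\Phi_0+\psi)-(1-\chi_K)A\log\jX.$$
Let $\cF^k$ be the space of smooth functions $F$ on $[-1,0]\times M$ that lie in $S^\infty$ on $\cV$ and satisfy
\begin{equation}\label{symb}
|\partial_t^j\nabla^lF|\lesssim\jX^{k-2j-l}\qquad\text{for all }j,l.
\end{equation}
By Proposition \ref{inner} and the choice of $A$, we have $\cN(\Phi_1)\in\cF^{-2}$. Moreover,
\begin{equation}\label{diff}
\begin{aligned}
\cN(\Phi_1+\Xi)={}&\cN(\Phi_1)+i\partial_t\Xi+\Delta\Xi+g(2\nabla\Phi_1+\nabla\Xi,\nabla\Xi)\\
&+e^{(p-1)\Re\Phi_1}\big(e^{(p-1)\Re\Xi}-1\big).
\end{aligned}
\end{equation}
Thus $\cN(\Phi_1+\Xi)\in\cF^{-2}$ whenever $\Xi\in\cF^0$.

We choose the Taylor series of $\Xi$ at $t=0$ by induction. Let $j\ge0$. Suppose that $\Xi^{(j)}=\sum_{l=1}^jt^l\Xi_l(X)$ belongs to $\cF^0$, and that $\cN(\Phi_1+\Xi^{(j)})=t^je_j(X)+O(t^{j+1})$. Since this function is in $\cF^{-2}$, we have $|\nabla^le_j|\lesssim\jX^{-2-2j-l}$. For the same reason, near $K$ every derivative of $e_j$ is $O(\rho(0,X)^n)$ for all $n$.

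Put $\Xi_{j+1}=ie_j/(j+1)$. As $\rho(0,X)\le\rho(t,X)$, we have $t^{j+1}\Xi_{j+1}\in\cF^0$. By \eqref{diff}, $\cN(\Phi_1+\Xi^{(j+1)})=O(t^{j+1})$ at every $X\notin K$. At points of $K$ this holds for every element of $\cF^{-2}$. This completes the induction.

Now let
$$\Xi=\sum_{j\ge1}\chi\Big(\frac t{\delta_j\jX^2}\Big)t^j\,\Xi_j(X).$$
For the $j$-th summand, the seminorms \eqref{symb} with $k=0$ and fewer than $j$ derivatives are $O(\delta_j)$. If $\delta_j\to0$ fast enough, $\Xi$ therefore satisfies \eqref{symb} with $k=0$ and has Taylor series $\sum t^j\Xi_j$ at $t=0$. Taylor's formula in $t$, the bounds on $\Xi_j$ near $K$, and $|t|\le\rho^2$ show that $\Xi\in S^\infty$. So $\Xi\in\cF^0$.

Let $\Phi=\Phi_1+\Xi$. Then $\cN(\Phi)$ belongs to $\cF^{-2}$ and vanishes to infinite order at $t=0$. Taylor's formula and \eqref{symb} give
\begin{equation}\label{Nb}
|\nabla^l\cN(\Phi)|\lesssim|t|^n\jX^{-2n}\qquad\text{for all }l,n.
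\end{equation}
Near $K$ we have $\Phi-\Phi_0\in S^{1/2}$, which gives (1). In that region $|U|$ is comparable to $\rho^{-\alpha}$ by Proposition \ref{smooth}, and $|\nabla^l\Phi_0|\lesssim\rho^{-2l}$ for $l\ge1$. Away from $K$, the function $\Phi+A\log\jX$ is bounded together with all its derivatives. This proves \eqref{vb}. Since $E=v\,\cN(\Phi)$, the bound \eqref{Eb} follows from \eqref{vb} and \eqref{Nb}.
\end{proof}

\section{Estimates on the error term}
The function $u=v+\varepsilon$ solves \eqref{NLS} if and only if
\begin{equation}\label{eps}
i\partial_t\varepsilon+\Delta\varepsilon+F(\varepsilon)+E=0,\qquad F(\varepsilon)=f(v+\varepsilon)-f(v).
\end{equation}

\subsection{The nonlinear estimate}
We use the norms
$$\|\varepsilon\|_k=\sum_{j+l\le k}\big\|\jX^j\nabla^l\varepsilon\big\|_{L^2},\qquad\|\varepsilon\|_{k,t}=\sum_{l=0}^k|t|^l\|\varepsilon\|_l,$$
and denote the corresponding space by $\cX^k$. The group $e^{is\Delta}$ is bounded on $\cX^k$, uniformly for $|s|\le1$. This is clear if $M$ is closed, where $\cX^k=H^k$. On $\R^N$ it follows from $Xe^{is\Delta}=e^{is\Delta}(X-2is\nabla)$. Consequently
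\begin{equation}\label{group}
\big\|e^{i(t-t')\Delta}\varepsilon\big\|_{k,t}\lesssim(t/t')^k\|\varepsilon\|_{k,t'},\qquad-1\le t\le t'<0.
\end{equation}
Let $k_0=2(A+N)+2$.

\begin{lemma}\label{tame}
Let $k\ge k_0$, $t\in[-1,0)$ and $\varepsilon\in\cX^k$. Put $\eta=\varepsilon/v(t)$ and $\Lambda_k=\sum_{l\le k/2}\|\nabla^l\eta\|_{L^\infty}$. Then
\begin{equation}\label{low}
\Lambda_k\lesssim|t|^{-k}\|\varepsilon\|_{k-1}.
\end{equation}
If $|\eta|\le\frac34$ and $\Lambda_k\le\Lambda$, then
\begin{equation}\label{Fb}
\|F(\varepsilon)\|_{k,t}\le\frac{C(k,\Lambda)}{|t|}\|\varepsilon\|_{k,t}.
\end{equation}
If $|\varepsilon|,|\tilde\varepsilon|\le|v(t)|$, then
\begin{equation}\label{lip}
|F(\varepsilon)-F(\tilde\varepsilon)|\lesssim|t|^{-1}|\varepsilon-\tilde\varepsilon|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{vb} we have $|v|^{p-1}\lesssim|t|^{-1}$, which gives \eqref{lip}. The same bounds give
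\begin{equation}\label{pt}
|t|^l|\nabla^lf(v)|\lesssim\frac{|v|}{|t|},\qquad|t|^l|\nabla^l\eta|\lesssim\frac1{|v|}\sum_{l'\le l}|t|^{l'}|\nabla^{l'}\varepsilon|.
\end{equation}
We have $|v|^{-1}\lesssim\jX^A$, and $A+N+l\le k-1$ for $l\le k/2$. So \eqref{low} follows from \eqref{pt} and the embedding $H^N\subset L^\infty$.

Since $f$ is multiplicative, $F(\varepsilon)=f(v)G(\eta)$ with $G(\eta)=f(1+\eta)-1$. The function $G$ is smooth on $\{|\eta|<1\}$ and vanishes at $0$. Expand $\nabla^l[G(\eta)]$ by the chain rule, for $l\le k$. In each product, at most one factor carries more than $k/2$ derivatives. Hence
$$|\nabla^l[G(\eta)]|\le C(k,\Lambda)\sum_{l'\le l}|\nabla^{l'}\eta|.$$
Combining this with \eqref{pt}, we get
$$|t|^l|\nabla^lF(\varepsilon)|\le\frac{C(k,\Lambda)}{|t|}\sum_{l'\le l}|t|^{l'}|\nabla^{l'}\varepsilon|.$$
Multiplying by $|t|^j\jX^j$, for $j+l\le k$, and taking $L^2$ norms proves \eqref{Fb}.
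\end{proof}

\subsection{Integration from the blow-up time}

\begin{proposition}\label{exact}
There exist $t_0<0$ and a smooth solution $\varepsilon$ of \eqref{eps} on $[t_0,0)\times M$ with $|\varepsilon|\le|v|/2$. For all $k$ and $n$, it satisfies $\varepsilon\in C([t_0,0),\cX^k)$ and $\|\varepsilon(t)\|_k\lesssim|t|^n$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Fix $k\ge k_0$, $n>2k$ and $t_1\in(-1,0)$. Let $\mathcal B$ be the set of $\varepsilon\in C([t_1,0),L^2)$ such that $\|\varepsilon(t)\|_{k,t}\le|t|^n$ for all $t$. We give it the distance $\sup_t|t|^{-n}\|\varepsilon(t)-\tilde\varepsilon(t)\|_{L^2}$. It is complete, by weak lower semicontinuity of the norms. Define
$$\Gamma\varepsilon(t)=-i\int_t^0e^{i(t-t')\Delta}\big(F(\varepsilon)+E\big)(t')\,dt'.$$

For $\varepsilon\in\mathcal B$, estimate \eqref{low} gives $\Lambda_k\lesssim|t|^{n-2k}$. This is at most $\frac12$ if $|t_1|$ is small. By \eqref{group}, \eqref{Fb} and \eqref{Eb},
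\begin{align*}
\|\Gamma\varepsilon(t)\|_{k,t}&\le C_k\int_t^0(t/t')^k|t'|^{n-1}\,dt'+C_{k,n}|t|^{n+1}\\
&=\Big(\frac{C_k}{n-k}+C_{k,n}|t|\Big)|t|^n,
\end{align*}
where $C_k$ does not depend on $n$. By \eqref{lip}, $\Gamma$ has Lipschitz constant at most $C/n$, with $C$ independent of $k$ and $n$. Hence, for $n\ge n(k)$ and $|t_1|$ small depending on $k$ and $n$, $\Gamma$ is a contraction of $\mathcal B$. Its fixed point $\varepsilon_{k,n}$ is continuous with values in $\cX^k$ and solves \eqref{eps}.

{\bf Step 2.} Let $n_0=n(k_0)$, and let $\varepsilon=\varepsilon_{k_0,n_0}$, defined on $[t_0,0)$. For $n\ge n_0$, the Lipschitz estimate with weight $|t|^{-n_0}$ shows that $\varepsilon_{k,n}=\varepsilon$ wherever both are defined. Thus, for all $k$ and $n$, we have $\|\varepsilon(t)\|_k\lesssim|t|^n$ for $t$ near $0$.

It remains to propagate this regularity to all of $[t_0,0)$. Let $k>k_0$, and assume that $\varepsilon\in C([t_0,0),\cX^{k-1})$. By \eqref{low}, $\Lambda_k$ is bounded on each compact subinterval, and we know that $|\eta|\le\frac12$.

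Lemma \ref{tame} and the usual contraction argument solve \eqref{eps} locally in $\cX^k$, from any negative time and any datum with $|\eta|\le\frac12$. We start from the value of $\varepsilon$ at a time close to $0$. By \eqref{lip}, the local solution coincides with $\varepsilon$. Estimate \eqref{Fb} is linear in the top norm, so Gronwall's lemma extends this $\cX^k$ solution down to $t_0$. By induction, $\varepsilon\in C([t_0,0),\cX^k)$ for all $k$.

Finally, $v+\varepsilon$ has no zero, so smoothness in $t$ follows from the equation.
\end{proof}

\section{Proof of Theorem \ref{MT}}
Let $u=v+\varepsilon$, with $v$ from Proposition \ref{app} and $\varepsilon$ from Proposition \ref{exact}. Then $u$ is a smooth solution of \eqref{NLS} on $[t_0,0)\times M$. Since $A\ge N$, \eqref{vb} shows that $u\in C([t_0,0),H^\infty)$.

{\bf Step 1.} \emph{The blow-up set.} By \eqref{low}, $u/v=1+O(|t|^n)$ for every $n$. As $|t|\le\rho^2$, Proposition \ref{app}(1) gives \eqref{asy}.

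The bound on $\|u(t)\|_{L^\infty}$ follows from \eqref{vb}. For $z\in K$ we have $T(z)=0$, so \eqref{asy} gives
$$|t|^{\alpha/2}|u(t,z)|=|Q(0)|+O(|t|^{1/4}).$$
This proves (2), and shows that $K$ is contained in the blow-up set.

On $M\setminus K$ the function $v$ is smooth up to $t=0$, and $\varepsilon(t)\to0$ with all its derivatives. Therefore $u(t)\to u^*:=v(0,\cdot)$ in $C^\infty_{\rm loc}(M\setminus K)$. In particular the blow-up set is exactly $K$.

{\bf Step 2.} \emph{The limit $u^*$.} Near $K$ we have $|u(t)|\lesssim\rho^{-\alpha}\le|x|^{-\alpha}$. This bound is locally square integrable because $2\alpha<d$. Away from $K$ we have $|u(t)|\lesssim\jX^{-A}$. Since $K$ has measure zero, dominated convergence gives $u(t)\to u^*$ in $L^2$.

If $X\notin K$, then $u^*$ is bounded near $X$, and the quotient in \eqref{dens} is $O(R^{2\alpha})$.

If $X\in K$, use coordinates $(z,x)$ centered at $X$ and orthonormal there. The function $T$ vanishes to infinite order at $X$. By \eqref{asy} and Proposition \ref{smooth}, for $x\ne0$,
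$$R^\alpha|u^*(Rz,Rx)|=\big|U\big(R^{-2}T(Rz),x\big)\big|(1+o(1))\longrightarrow|c_0|\,|x|^{-\alpha}\qquad\text{as }R\to0.$$
The left side is bounded by $C|x|^{-\alpha}$. Since $2s_N=N-2\alpha$, dominated convergence yields \eqref{dens} with
$$c_*=|c_0|^2\int_{|z|^2+|x|^2<1}|x|^{-2\alpha}\,dz\,dx>0.$$
This proves (3) and completes the proof of Theorem \ref{MT}. \qed

\end{document}
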